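\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\M{\mathcal{M}}
\def\half{\tfrac12}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}

\begin{document}

\title{The sharp exponent in the Yoccoz inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that if a quadratic polynomial with connected Julia set has a repelling fixed point of combinatorial rotation number $p/q\ne0$, then the logarithm of its multiplier lies within $C(\log q)^{10}/q^2$ of $2\pi i p/q$. The constant is absolute and there is no condition on $p/q$. The classical Pommerenke-Levin-Yoccoz inequality gives $C/q$. We deduce upper and lower bounds for the diameter of every limb of the Mandelbrot set which agree up to a power of $\log q$. This establishes Milnor's conjecture on the size of limbs up to a logarithmic factor. We also reduce from $3$ to the conjectured value $2$, again up to a logarithmic factor, the exponent in the Buff-Ch\'eritat bound for the radius of parabolic explosion.
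\end{abstract}

\section{Introduction}\label{intro}

Let $Q_c(z)=z^2+c$ and let $\M$ be the Mandelbrot set. For $c\notin[1/4,\infty)$ the {\it alpha-fixed-point} of $Q_c$ is $\alpha=(1-\sqrt{1-4c})/2$, and its multiplier is $\zeta=2\alpha$. For $c\notin[0,\infty)$ we write
$$\zeta=e^{2\pi i\tau},\qquad 0<\re\tau<1 .$$
If $c\in\M$ and $\alpha$ is repelling, the external rays landing at $\alpha$ are permuted with a {\it combinatorial rotation number} $p/q\in(0,1)$. (Fractions are always in lowest terms.) The parameters with a given rotation number, together with the {\it root} at which $\tau=p/q$, form the {\it limb} $L_{p/q}$. The inequality of Pommerenke, Levin and Yoccoz \cite{P,Le,H} shows that $|\tau-p/q|=O(1/q)$ on $L_{p/q}$.\\

Milnor conjectured that the true size of the limbs is $O(1/q^2)$; see \cite[\S1, Question 12]{Bi}, where $O((\log q)/q^2)$ is proposed as an alternative. Bullett and Lomonaco \cite{BL} found an inequality of this strength for matings of quadratic maps with the modular group. For $p/q\le1/2$ their bound has order $p\log(q/p+1)/q^2$. The improvement comes from the parabolic generators of the group, and it disappears when $p/q$ stays away from $0$ and $1$. We show that for polynomials the exponent $2$ holds at every rotation number.

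\begin{thm}\label{Yoccoz}
There is an absolute constant $C$ with the following property. If $c\in\M$ and $Q_c$ has a repelling fixed point of multiplier $\zeta$ and combinatorial rotation number $p/q\in(0,1)$, then the value of $\log\zeta$ with imaginary part in $(0,2\pi)$ satisfies
$$\left|\log\zeta-2\pi i\,\frac pq\right|\le C\,\frac{(\log q)^{10}}{q^2}.$$
\end{thm}

The proof takes place outside $\M$. Let $G_c$ be the Green's function of $Q_c$. To each irrational $\omega\in(0,1)$ there corresponds a {\it Sturmian angle} $\theta(\omega)$, whose orbit under doubling is ordered like an orbit of the rotation by $\omega$ (Section \ref{sturm}). Our main estimate locates the parameter ray of this angle at every potential.

\begin{thm}\label{rays}
Let $\omega\in(0,1)$ be irrational, let $N\ge2$, and let $p_b/b<\omega<p_a/a$ be the nearest fractions on either side of $\omega$ with denominator at most $N$. If $c\notin\M$ has external angle $\theta(\omega)$ and $G_c(0)=2^{-N-1/2}$, then
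$$|a\tau-p_a|^2+|b\tau-p_b|^2\le C(\log N)^{10}\,|\im\tau|,$$
where $C$ is an absolute constant.
\end{thm}

The two rays which enclose a limb are limits of Sturmian rays, so Theorem \ref{Yoccoz} will follow by the maximum principle. Theorem \ref{rays} also keeps each limb away from the roots of the others. Put $P_\tau(z)=e^{2\pi i\tau}z+z^2$, and let $R(p/q)$ be the largest $R$ such that the $q$th iterate of $P_\tau$ has no multiple fixed point for $0<|\tau-p/q|<R$. Buff and Ch\'eritat \cite{BC} proved that $R(p/q)\ge1/q^3$, and recorded the conjecture that the correct exponent is $2$.

\begin{thm}\label{explosion}
There is an absolute constant $\kappa>0$ such that for all $p/q\in(0,1)$
$$R(p/q)\ge\frac{\kappa}{q^2(\log q)^{10}}.$$
\end{thm}

The last estimate yields a lower bound for limbs, so the exponent in Theorem \ref{Yoccoz} cannot be improved along any sequence of rotation numbers.

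\begin{cor}\label{limbs}
There is an absolute constant $C$ such that for all $p/q\in(0,1)$
$$\frac{1}{C(\log q)^{10}}\cdot\frac{\sin(\pi p/q)}{q^2}\le\diam L_{p/q}\le C(\log q)^{10}\cdot\frac{\sin(\pi p/q)}{q^2}.$$
\end{cor}

We have not removed the logarithmic factor, so the bounds $O(1/q^2)$ and $O((\log q)/q^2)$ themselves are not proved here. Table \ref{compare} summarises the comparison with earlier results.\\

\begin{table}
\centering
{\small
\begin{tabular}{|c|c|c|c|}
\hline
{\it Family} & {\it Rotation numbers} & {\it Order of bound} & {\it Reference}\\
\hline\hline
$Q_c$ & all & $1/q$ & \cite{P,Le,H}\\
\hline
modular matings & $p/q\le1/2$ & $p\log(q/p+1)/q^2$ & \cite{BL}\\
\hline
$Q_c$ & continued fraction of length $n$ & $C_n/q^2$ & \cite{Kap}\\
\hline
$Q_c$ & all & $(\log q)^{10}/q^2$ & Theorem \ref{Yoccoz}\\
\hline
\end{tabular}}
\caption{\it Upper bounds for $|\log\zeta-2\pi ip/q|$}\label{compare}
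\end{table}

The classical proof, like that in \cite{BL}, applies a length-area estimate to the part of the quotient torus at $\alpha$ which comes from the complement of the filled Julia set or limit set. We use a different subset of the torus. For $c$ as in Theorem \ref{rays}, two rays meet at the critical point and cut the plane into halves $A\ni\alpha$ and $H=-A$. The pull-backs of $H$ towards $\alpha$ are disjoint, so $H$ embeds in the torus. It therefore suffices to bound the hyperbolic diameter $\lambda$ of a certain finite subset of $H$.

We bound $\lambda$ in terms of itself. The pull-backs of $H$ share an area $O(N)$ in the hyperbolic metric of the complement of the critical orbit. Hence a path of length $\lambda$ in $H$ has pull-backs of length $O(\sqrt\lambda)$ in that metric. After $N+1$ more pull-backs these paths are also short in the hyperbolic metric of $A$, and the symmetry $z\to-z$ returns them to $H$. The combinatorics of the rotation allows us to cross $H$ using few such paths, and we obtain
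$$\lambda\le C(\sqrt\lambda+\log N)(\log N)^5 .$$

Sections \ref{prelim} and \ref{tiles} set up the argument. Section \ref{chains} contains its combinatorial part. We prove Theorem \ref{rays} in Section \ref{main}, and the other statements in Section \ref{param}.\\

\noindent{\bf Related work.}
Kapiamba \cite{Kap} used parabolic implosion to prove Milnor's conjecture for rationals whose modified continued fraction has a given length, with a constant depending on that length. Dudko, Lyubich and Selinger \cite{DLS} proved that the centres of satellite components scale like $1/q^2$ near Siegel parameters of periodic type. Dudko and Lyubich \cite{DL} obtained uniform a priori bounds on the main cardioid itself. We use none of these results. Cutting the plane along rays to the critical orbit is familiar from the spider algorithm \cite{HS}. The contraction of pieces of rays in the hyperbolic metric of the complement of the postcritical set is a standard tool in landing theorems, see \cite{DH,BLyu}. The general plan of proving a bound by showing that a large degeneration cannot reproduce itself is that of Kahn \cite{Kahn}.

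\section{Preliminaries: Sturmian angles and hyperbolic geometry}\label{prelim}

{\bf Notation.} We write $x\lesssim y$ if $x\le Cy$ for an absolute constant $C$. Hyperbolic metrics have curvature $-1$, and $d_W$ is the hyperbolic distance in a domain $W$. The letter $\sigma$ denotes a sign.

\subsection{Gaps and returns}\label{sturm}

We recall the following facts from \cite{BS}. For irrational $\omega\in(0,1)$ there is a unique $\theta=\theta(\omega)\in(0,1)$ whose orbit under doubling lies in the semicircle $(\theta/2,\theta/2+1/2)$ and has rotation number $\omega$. Put
$$\vartheta_-=\theta/2-1/2,\qquad\vartheta_+=\theta/2,\qquad J_0=(\vartheta_-,\vartheta_+),$$
and let $J_{k+1}$ be the preimage of $J_k$ under doubling which lies in that semicircle. The {\it gaps} $J_k$ are intervals of length $2^{-k-1}$ with disjoint closures. There is a monotone degree one map of $\R/\Z$ which collapses $\overline{J_k}$ to $-k\omega$, is injective elsewhere, and sends $2^{j-1}\theta$ to $j\omega$ for $j\ge1$. As $\omega$ tends to $p/q$ from below or above, $\theta(\omega)$ tends to the angle $\theta_-$ or $\theta_+$ of one of the two parameter rays landing at the root of $L_{p/q}$, and $\theta_+-\theta_-=1/(2^q-1)$.

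Let $\mu_k$ be the midpoint of $J_k$. Since the gaps have total length $1$,
\begin{equation}\label{short}
\text{an arc which meets no $J_j$ with $j<k$ has length at most $2^{-k}$.}
\end{equation}

Let $\varepsilon^+_k$ and $\varepsilon^-_k$ be the fractional parts of $-k\omega$ and $k\omega$. We call $k\ge1$ a {\it $\sigma$-return} if $\varepsilon_k^\sigma<\varepsilon_j^\sigma$ for all $1\le j<k$. Its {\it successor} $k'$ is the next $\sigma$-return. Leaving $J_0$ through $\vartheta_\sigma$ we meet $J_{k'}$ before $J_k$.

\begin{lemma}\label{arcs}
In this direction, the arc between $J_0$ and $J_k$ has length at most $2^{-k'}$, and it contains $2^{j-1}\theta$ only if $j\ge k'-k$. The arc between $J_{k'}$ and $J_k$ has length at most $2^{-2k'}$.
\end{lemma}

{\bf Proof} Note that $\varepsilon^\sigma_j<\varepsilon^\sigma_k$ implies $j\ge k'$. With (\ref{short}) this gives the first bound. If the first arc contains $2^{j-1}\theta$ then $\varepsilon^\sigma_{k+j}<\varepsilon^\sigma_k$, so $k+j\ge k'$. If the second arc contains $J_j$ then $j>k'$ and $\varepsilon^\sigma_{j-k'}=\varepsilon^\sigma_j-\varepsilon^\sigma_{k'}<\varepsilon^\sigma_k$, so $j\ge2k'$. \qed\\

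We use two standard descriptions of the returns. First, for $N\ge1$ the last $+$-return and the last $-$-return not exceeding $N$ are the denominators $a$ and $b$ of Theorem \ref{rays}, and $bp_a-ap_b=1$. The first return of either sign exceeding $N$ is $a+b$. In the cyclic order of $J_0,\dots,J_{a+b-1}$, the gap $J_k$ is followed by $J_{k+a}$ if $k<b$, and by $J_{k-b}$ otherwise.

Secondly, suppose $\omega=[0;n_1,n_2,\dots]<1/2$. Put $q_{-1}=0$, $q_0=1$, $q_{i+1}=n_{i+1}q_i+q_{i-1}$ and $\sigma_i=(-1)^{i+1}$. The returns are $q_0$, with sign $\sigma_0$, and the numbers $q_{i-1}+jq_i$ for $i\ge0$ and $1\le j\le n_{i+1}$, with sign $-\sigma_i$. Consequently, for $i\ge0$:

\begin{itemize}
\item[(R1)] the $\sigma_i$-return $q_i$ has successor $q_i+q_{i+1}$, while every return $k$ not of this form has successor at most $2k$;
\item[(R2)] $q_{i-1}+q_i$ is a $(-\sigma_i)$-return whose successor is at least $q_{i-1}+2q_i$.
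\end{itemize}

\subsection{Two lemmas on the hyperbolic disc}

We call a conformal metric $\rho|dz|$ {\it subharmonic} if $\log\rho$ is subharmonic. Examples are hyperbolic metrics, the metrics $|dF|$ with $F$ holomorphic, and holomorphic pull-backs of these.

\begin{lemma}\label{lengtharea}
If $\gamma$ is a geodesic segment of length $\ell$ in a simply connected hyperbolic domain $W$, and $\rho$ is a subharmonic metric on $W$, then
$$\len_\rho(\gamma)^2\lesssim\ell\,\area_\rho(W).$$
\end{lemma}

{\bf Proof} Let $u$ be the ratio of $\rho$ to the hyperbolic metric. The mean value inequality, in a uniformising coordinate centred at $z$, shows that $u(z)^2$ is at most a constant times the $\rho$-area of the hyperbolic ball of radius $1$ about $z$. A given point lies in this ball only for $z$ in a part of $\gamma$ of length at most $2$. Hence $\int_\gamma u^2\,ds\lesssim\area_\rho(W)$. Now apply the Cauchy-Schwarz inequality. \qed

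\begin{lemma}\label{return}
Let $F:\D\to\D$ be holomorphic and let $z_j=F^j(z_0)$. If $d_\D(z_0,z_1)\le B$ and $d_\D(z_0,z_n)\le B$, then $d_\D(z_0,z_j)\le4B+2\log n$ for $1\le j\le n$.
\end{lemma}

{\bf Proof} By the Schwarz and Wolff lemmas there is a function $u$, either the distance to a fixed point or a Busemann function, with $u\circ F\le u$. So $u(z_0)-B\le u(z_j)\le u(z_0)$ for $j\le n$. Choose $w_j$ within distance $B$ of $z_j$ on the level set of $u$ through $w_0=z_0$. Then $d_\D(w_j,w_{j+1})\le3B$. On a circle or horocycle the function $\sinh(d_\D/2)$ is proportional to Euclidean distance in a suitable model, so it satisfies the triangle inequality. Thus
$$\sinh(d_\D(z_0,w_j)/2)\le n\sinh(3B/2)\le\sinh(3B/2+\log n),$$
and the lemma follows. \qed

\section{The dynamical plane on a Sturmian ray}\label{tiles}

Until the end of Section \ref{main} we fix $\omega,N,c,a,b$ as in Theorem \ref{rays}. By complex conjugation we may assume $\omega<1/2$. For bounded $N$ the parameter $c$ lies in a compact subset of $\C\setminus\M$, where $|\im\tau|$ is bounded above and below, and the theorem is trivial. We may therefore assume that $N$ exceeds any given absolute constant. We put
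$$f=Q_c,\quad G=G_c,\quad L=\log N,\quad m=a+b\ge N+1,\quad s=\max(a,b)\ge\tfrac{N+1}{2}.$$

\subsection{B\"ottcher coordinates and tiles}

For $t<N+\half$ let $\psi(\vartheta,t)$ be the point with external angle $\vartheta$ and potential $2^{-t}$. We call $t$ its {\it time}, and we call curves of constant time {\it horizontal} and curves of constant angle {\it vertical}. The map $\psi$ is conformal in the variable $2^{-t}+2\pi i\vartheta$, and
$$f(\psi(\vartheta,t))=\psi(2\vartheta,t-1),\qquad-\psi(\vartheta,t)=\psi(\vartheta+\half,t).$$
For $j\ge1$ the point $c_j=f^j(0)$ equals $\psi(2^{j-1}\theta,N+\half-j)$. Let $R_j$ be the vertical {\it slit} from $c_j$ to infinity, including $c_j$.

The curve $f^{-1}(R_1)$ consists of $0$ and the rays of angles $\vartheta_\pm$. It divides $\C$ into a domain $H$, which contains the angles in $J_0$, and the domain $A=-H$, which contains all the slits. Let
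$$g:\C\setminus R_1\to A,\qquad h=-g:\C\setminus R_1\to H$$
be the two inverse branches of $f$. Then $g(R_{j+1})=R_j$, and both branches map the simply connected domain $\Omega=\C\setminus\bigcup_jR_j$ into itself. Since $g$ is injective and $g(\Omega)\cap H=\emptyset$, the {\it tiles} $g^k(H)$, $k\ge0$, are pairwise disjoint. In B\"ottcher coordinates $g^k$ maps $J_0$ affinely onto $J_k$ and adds $k$ to the time, as long as the resulting time is less than $N+\half$.

The Jordan domain $\{G<G(c)\}$ lies in $\Omega$. Its image $D$ under $g$ is one of the two components of $\{G<G(0)\}$. So $g$ has an attracting fixed point in $D$, which attracts all of $\Omega$. This point is $\alpha$, because the other fixed point of $f$ is the landing point of the ray of angle $0$, which runs in $H$. There is therefore a univalent Koenigs map $\varphi:\Omega\to\C$ with $\varphi\circ g=\varphi/\zeta$.

We truncate at time $-\half$:
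$$U=\{G<\sqrt2\},\qquad\Omega_0=\Omega\cap U,\qquad V=H\cap U.$$
These domains are simply connected, and $D\subset-V$. We abbreviate $d_V$ to $d$. For $k\ge1$ the map $h_k=-g^k=h\circ g^{k-1}$ sends $V$ into itself.

\begin{defn}
For integers $0\le t\le N$ put
$$e_\pm(t)=\psi(\vartheta_\pm\mp2^{-t-2},t)\in V.$$
Let $o=e_+(0)=e_-(0)$ and $o_k=g^k(o)$. Define
$$\lambda=1+\max_{\sigma,t}d(o,e_\sigma(t)),\qquad\delta=\sqrt\lambda+L.$$
\end{defn}

Thus $o_k=\psi(\mu_k,k)$ for $k\le N$. Estimating the hyperbolic metric along straight segments in the rectangle $\psi(J_0\times(-\half,N+\half))\subset V$ gives
\begin{equation}\label{crude}
\lambda\lesssim N,\qquad d(o,-o_k)\lesssim k\quad(1\le k\le N).
\end{equation}

Consider two points at the same integer time $t\le N$, joined by a horizontal arc whose set of angles $I$ has length at most $2^{3-t}$. We call them {\it neighbours in $W$} if $W\supset\psi(I'\times(t-\half,t+\half))$, where $I'$ is the open $2^{-t-2}$-neighbourhood of $I$. Neighbours in $W$ are at bounded $d_W$-distance, by the Schwarz lemma.

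Finally let $v=\psi(\theta,N)$, a point just beyond the end of $R_1$. It lies in the annulus $Z=\{G(0)<G<G(c)\}\subset\Omega_0$.

\begin{lemma}\label{critical}
We have $d(e_\pm(N),h(v))\lesssim1$ and $d_{\Omega_0}(g(v),h(v))\lesssim1$. For $k\ge1$ we have $d_D(g^{k+1}(v),g^k(h(v)))\lesssim1$.
\end{lemma}

{\bf Proof} The map $f$ sends $V$ conformally onto $f(U)\setminus R_1$, and sends $e_\pm(N)$ to $\psi(\theta\mp2^{-N-1},N-1)$. Join this point to $v$ by a vertical segment followed by a horizontal one. After rescaling the B\"ottcher coordinate by $2^N$, this path and the slit form a fixed figure, which proves the first bound.

Let $W$ be the preimage under $f$ of the rectangle with angles $|\vartheta-\theta|<2^{-N}$ and times in $(N-\frac34,N+\frac14)$. It is a double cover of a fixed figure, branched over $c$, so $d_W(g(v),h(v))$ is an absolute constant. On $W$ we have $G<G(c)$. Hence $W\subset\Omega_0$, and $g^k(W)\subset D$ for $k\ge1$. \qed

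\subsection{A loop around the fixed point}

For $t\in\{a,b\}$ let $I_t$ be the open arc consisting of $J_0$, $J_t$ and the arc between them, taken in direction $+$ for $a$ and $-$ for $b$. The successor of $t$ is at least $m$. So by Lemma \ref{arcs} the rectangle
$$S_t=\psi\big(I_t\times(N+\half-m+t,\ N+\half)\big)$$
meets no slit. It contains $B_t=\psi(I_t\times(t-\half,t+\half))$, and $e_+(a),o_a$ are neighbours in $B_a$. Let $\gamma_a$ be the geodesic of $V$ from $o$ to $e_+(a)$, followed by the geodesic of $B_a$ from there to $o_a$. Define $\gamma_b$ in the same way, using $e_-(b)$. Both paths lie in $\Omega_0\setminus\{\alpha\}$.

\begin{lemma}\label{loop}
The paths $g^k(\gamma_a)$, $0\le k<b$, and the reversed paths $g^k(\gamma_b)$, $0\le k<a$, form a loop $\Pi$ through $o_0,\dots,o_{m-1}$ which winds once around $\alpha$.
\end{lemma}

{\bf Proof} The equipotential of time $N$ winds once around $\alpha$, and visits the tiles $g^k(H)$, $0\le k<m$, in the cyclic order of their gaps. For $k<b$ its arc from angle $\mu_k$ to angle $\mu_{k+a}$ is the image under $g^k$ of the horizontal arc from $\mu_0$ to $\mu_a$ at time $N-k$. This last arc lies in $S_a$. Extending it vertically at both ends, inside $H$ and $g^a(H)$, gives a path from $o$ to $o_a$ which is homotopic to $\gamma_a$ in $H\cup S_a\subset\Omega\setminus\{\alpha\}$. The same holds for the arcs from $\mu_{k+b}$ to $\mu_k$, with $k<a$, and the reverse of $\gamma_b$. The tiles are simply connected and avoid $\alpha$, so $\Pi$ is homotopic to the equipotential in $\C\setminus\{\alpha\}$. \qed

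\begin{prop}\label{torus}
There is an integer $j$ such that $\tau'=\tau-j$ satisfies
$$|a\tau'-p_a|^2+|b\tau'-p_b|^2\lesssim\lambda\,|\im\tau|.$$
\end{prop}

{\bf Proof} Since $\varphi(o_t)=\zeta^{-t}\varphi(o)$, there are integers $r_t$ with
$$\int_{\gamma_t}\frac{d\varphi}{\varphi}=2\pi i(r_t-t\tau),\qquad t\in\{a,b\}.$$
Lemma \ref{loop} gives $br_a-ar_b=1$, so $(r_a,r_b)=(p_a,p_b)+j(a,b)$ for some $j$. Each of $V,B_a,B_b$ is disjoint from its images under the iterates of $g$. (For $B_t$ this is because $g$ halves the potential.) So each embeds in the torus $\C^*/(\times\zeta)$, which has area $4\pi^2|\im\tau|$ in the metric $|d\varphi/\varphi|$. Apply Lemma \ref{lengtharea} to the two parts of each $\gamma_t$. \qed

\subsection{The postcritical metric}

Let $X=U\setminus\{c_1,\dots,c_N\}$, with hyperbolic metric $\rho_X$. As $c_{N+1}\in\partial U$, we have $f^{-1}(X)\subset X$, and $f^k:f^{-k}(X)\to X$ is a covering for all $k$. Lift $\Omega_0$ to the universal cover $\D$ of $X$. Departing from our general notation, we let $d_X$ denote the distance {\it on $\Omega_0$} induced from $\D$. Thus $d_X(z,w)$ is the least $\rho_X$-length of a path from $z$ to $w$ which is homotopic in $X$ to a path in $\Omega_0$.

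Clearly $d_X\le d_W$ for every domain $W\subset\Omega_0$. By the covering property, $g$ and $h$ extend from $\Omega_0$ to holomorphic self-maps of $\D$. In particular they do not expand $\rho_X$ or $d_X$.

\begin{lemma}\label{lift}
Let $\Gamma$ be a path in $X$, homotopic in $X$ to a path of $\rho_X$-length $\ell$. If a lift of $\Gamma$ under $f^{N+1}$ has its ends in $D$, then they are at $d_D$-distance at most $\ell$. In particular
$$d_D(g^{N+1}(z),\alpha)\le d_X(z,\alpha)\qquad(z\in\Omega_0).$$
\end{lemma}

{\bf Proof} The lift determines a holomorphic map from $\D$ into $f^{-N-1}(U)=\{G<G(0)\}$, and hence into the component $D$. Apply the Schwarz lemma. \qed\\

We call a path {\it basic} if it is $\gamma_a$, $\gamma_b$, or the geodesic of $V$ from $o$ to some $e_\sigma(t)$. Let $\rho$ be a subharmonic metric on an open set $Y$ containing $g^k(V\cup B_a\cup B_b)$ for all $k\ge1$. Lemma \ref{lengtharea} and the disjointness used above give, for every basic path $\gamma$,
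\begin{equation}\label{sum}
\sum_{k\ge1}\len_\rho(g^k(\gamma))^2\lesssim\lambda\,\area_\rho(Y).
\end{equation}

\begin{lemma}\label{root}
If $\gamma$ is basic and $k\ge N/4$, then $g^k(\gamma)$ has $\rho_X$-length $\lesssim\sqrt\lambda$.
\end{lemma}

{\bf Proof} These lengths are non-increasing in $k$. By (\ref{sum}) it therefore suffices to show that $Y=X\cap\{G<1/\sqrt2\}$ has $\rho_X$-area $\lesssim N$.

The surface $X'=\C\setminus\{c_1,\dots,c_N\}$ has hyperbolic area $2\pi(N-1)$. The parameter $c$ lies in the compact set $\{|c|\ge1/4,\ G_c(0)\le1\}$, on which $c_2-c_1=c^2\ne0$. By compactness and the joint continuity of $G_c(z)$, the hyperbolic distance in $\C\setminus\{c_1,c_2\}$ from $Y$ to $\C\setminus U$ is at least an absolute constant $r>0$. The same is then true in $X'$. The Schwarz lemma gives $\rho_X\le\coth(r/2)\rho_{X'}$ on $Y$. \qed

\section{Chains of tiles}\label{chains}

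In this section $d'$ denotes either $d$ or the restriction of $d_X$ to $V$. In both cases $d'\le d$, the maps $h_k$ do not expand $d'$, and Lemma \ref{return} applies to their orbits.

\begin{prop}\label{chain}
Let $B\ge L$. Suppose that $d'(o,h_k(o))\le B$ for all $k\ge1$, and that $d'(o,e_\pm(N))\le B$. Then $d'(o,e_\pm(t))\lesssim BL^2$ for all $0\le t\le N$.
\end{prop}

{\bf Proof}\\

{\it Step 1: a recursion along the boundary of $H$}\\

Let $k$ be a $(-\sigma)$-return with successor $k'$. Measure angles in $J_0$ by their distance $y$ from $\vartheta_\sigma$. Adding $\half$ interchanges $\vartheta_+$ and $\vartheta_-$, and $h_k$ sends $J_0$ to $J_k+\half$. So by Lemma \ref{arcs} it acts on angles by
\begin{equation}\label{affine}
y\to\eta+2^{-k}y,\qquad\text{where }0<\eta\le2^{-k'}.
\end{equation}
Suppose that $jk\le t\le\min(k',N)$. Then $h_k^j(e_\sigma(t-jk))$ has time $t$, its angle differs from that of $e_\sigma(t)$ by at most $2\eta\le2^{1-t}$, and this angle is at least $2^{-t-2}$ from both ends of $J_0$. The two points are neighbours in $V$, so
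\begin{equation}\label{rec}
d'\big(e_\sigma(t),\,h_k^j(e_\sigma(t-jk))\big)\lesssim1 .
\end{equation}

{\it Step 2: times which are easy to reach}\\

Put $u_{-2}=u_{-1}=0$ and $u_i=q_0+\dots+q_i$. By induction $u_{i-2}\le q_i$. If $u_i\le N$, then by (R2) we may apply (\ref{rec}) with $\sigma=\sigma_i$, $k=q_{i-1}+q_i$, $j=1$ and $t=u_i=k+u_{i-2}$. This gives
$$d'(o,e_{\sigma_i}(u_i))\le d'(o,e_{\sigma_i}(u_{i-2}))+B+O(1).$$
Since $\sigma_{i-2}=\sigma_i$ and $i\lesssim L$, we conclude that
\begin{equation}\label{easy}
d'(o,e_{\sigma_i}(u_i))\lesssim BL\qquad\text{whenever }u_i\le N.
\end{equation}

{\it Step 3: orbits of $h_k$}\\

For a $(-\sigma)$-return $k\le N$ with successor $k'$, put
$$E(k)=\max\{d'(o,h_k^j(o)):jk\le\min(k',N)\}.$$
(For $k=1$ this depends also on $\sigma$.) If $k'\le2k$ then $E(k)\le2B$. Otherwise (R1) shows that $k=q_i$, $\sigma=-\sigma_i$ and $k'=nk+q_{i-1}$, where $n=n_{i+1}+1$.

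Suppose first that $k'+k\le N$. The two points
$$z=h_k^n(e_\sigma(u_{i-1})),\qquad w=h_{k'}(e_{-\sigma}(u_{i-2}))$$
have the same time $t=k'+u_{i-2}\le k'+k$. By (\ref{affine}), the coordinate $y$ of $z$ lies in $[\eta,\ \eta+2^{1-k'-k}+2^{-t-2}]$. By the last part of Lemma \ref{arcs}, that of $w$ lies in $[\eta-2^{-2k'}-2^{-t-2},\ \eta]$. Both angles are at least $2^{-t-2}$ from the ends of $J_0$. So $z$ and $w$ are neighbours in $V$. Passing through $h_{k'}(o)$, $w$ and $z$, and using (\ref{easy}) twice, we find $d'(o,h_k^n(o))\lesssim BL$. Lemma \ref{return} now gives
\begin{equation}\label{orbit}
E(k)\lesssim BL.
\end{equation}

We call the remaining returns {\it exceptional}. They satisfy $q_i\le N<q_{i+1}+2q_i$, and since $q_{i+3}\ge q_{i+1}+2q_i$ there are at most three of them. Let $\Delta(T)$ be the maximum of $d'(o,e_\pm(t))$ over $t\le T$. For exceptional $k$ put $T=\min(k',N)$. Then $d'(o,e_\sigma(T))\lesssim B$: this is a hypothesis if $T=N$, and follows from (\ref{rec}) for the return $k'$ otherwise. Write $T=jk+r$ with $0\le r<k$. By (\ref{rec}), $d'(o,h_k^j(o))\lesssim B+\Delta(k-1)$. So Lemma \ref{return} gives
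\begin{equation}\label{exceptional}
E(k)\lesssim B+\Delta(k-1).
\end{equation}

{\it Step 4: arbitrary times}\\

Given $\sigma$ and $1\le t\le N$, let $k$ be the largest $(-\sigma)$-return not exceeding $t$, and write $t=jk+r$ with $0\le r<k$. Then $r<t/2$, and by (\ref{rec})
$$d'(o,e_\sigma(t))\le d'(o,e_\sigma(r))+E(k)+O(1).$$
Repeating this, we reach time $0$ after $O(L)$ steps, with strictly decreasing values of $k$. Hence by (\ref{orbit}) and (\ref{exceptional}), for all $T\le N$,
$$\Delta(T)\lesssim BL^2+\sum_{\text{exceptional }k\le T}\Delta(k-1).$$
Applying this inequality at most four times gives $\Delta(N)\lesssim BL^2$. \qed

\section{The proof of Theorem \ref{rays}}\label{main}

We shall apply Proposition \ref{chain} first to $d_X$ and then to $d$. There are five steps.\\

{\it Step 1: $d_X(\alpha,o_k)\lesssim\delta$ for $k\ge N/4$, and $d_X(\alpha,v)\lesssim\delta$}\\

Let $K=\lceil N/4\rceil$. By Lemmas \ref{loop} and \ref{root}, the loop $g^K(\Pi)$ winds once around $\alpha$, and consists of $m\le2N$ paths of $\rho_X$-length $\lesssim\sqrt\lambda$. It still winds around $\alpha$ when $\Omega_0$ is embedded in $\D$. A loop which winds around a hyperbolic disc of radius $r$ has length at least $2\pi\sinh r$. So some point of our loop is within distance $\log(N\sqrt\lambda)+O(1)$ of $\alpha$. Therefore $d_X(\alpha,o_j)\lesssim\delta$ for some $j<K+m$.

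Since $g$ fixes $\alpha$ and does not expand $d_X$, the same bound holds for all larger $j$. For $k\ge K$ we have $d_X(o_k,o_{k+m})\lesssim\sqrt\lambda$ by Lemma \ref{root}, and the first assertion follows.

Let $\sigma$ be the sign of the return $s$. The arc between $J_0$ and $J_s$ has length at most $2^{-m}$, and doubling sends it to an arc between $\theta$ and $J_{s-1}$. So $v$ and $g^{s-1}(e_{-\sigma}(N+1-s))$ are neighbours in $Z$. As $s-1\ge N/4$, Lemma \ref{root} places the second point within $d_X$-distance $O(\sqrt\lambda)$ of $o_{s-1}$. This proves the second assertion.\\

{\it Step 2: $d(o,-\alpha)\lesssim\delta$}\\

Uniformise $-V$ by $\D$ so that $-o$ goes to $0$ and $\alpha$ goes to $r\in(0,1)$. In this coordinate put $F(z)=-\log(1-rz)$, and let $x=F(\alpha)=-\log(1-r^2)$. Then $F(-o)=0$, and $F$ is $1$-Lipschitz for the hyperbolic metric. The metric $|dF|$ has area $\pi x$, and $d(o,-\alpha)=d_{-V}(-o,\alpha)\le x+\log4$.

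Applying (\ref{sum}) to $|dF|$ on $Y=-V$ gives
$$\sum_{k\ge1}|F(o_{k+s})-F(o_k)|^2\lesssim\lambda x.$$
Let $M=\lceil\sqrt\lambda\rceil$, which is at most $N$ by (\ref{crude}). For some $1\le k\le M$ we then have
$$|F(o_{k+3s})-F(o_k)|\lesssim\sqrt{\lambda x/M}.$$
By (\ref{crude}), $|F(o_k)|\lesssim M$. Since $k+3s-N-1\ge N/4$, Step 1 and Lemma \ref{lift} give $d_D(o_{k+3s},\alpha)\lesssim\delta$, and so $|F(o_{k+3s})-x|\lesssim\delta$. Thus $x\lesssim M+\sqrt{\lambda x/M}+\delta$. It follows that $x\lesssim M+\lambda/M+\delta\lesssim\delta$.\\

{\it Step 3: $d_X(\alpha,o)\lesssim\delta$, and $d_X(o,e_\pm(t))\lesssim\delta L^2$ for all $t$}\\

Consider the sequence of points
$$\alpha,\quad g(v),\quad h(v),\quad h(\alpha)=-\alpha,\quad o.$$
Consecutive points are at $d_X$-distance $\lesssim\delta$, by Step 1, Lemma \ref{critical}, Step 1 again and Step 2. So $d_X(\alpha,o)\lesssim\delta$. With Lemma \ref{critical} we also get $d_X(o,e_\pm(N))\lesssim\delta$. Since $h_k(\alpha)=-\alpha$,
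$$d_X(o,h_k(o))\le d_X(o,-\alpha)+d_X(\alpha,o)\lesssim\delta .$$
Now apply Proposition \ref{chain} to $d_X$.\\

{\it Step 4: $d_D(\alpha,g(v))\lesssim\delta L^3$}\\

Put $k=m-N-1$, so that $0\le k<N$, and let $\xi=\psi(\mu_k,0)$. Then $g^N(\xi)=\psi(\mu_{m-1},N)$. Since $m$ is a return, $\mu_m$ is within $2^{-m}$ of an end of $J_0$, so $\mu_{m-1}$ is within $2^{-N}$ of $\theta$. Hence $g^N(\xi)$ and $v$ are neighbours in $Z$. As $g(Z)\subset D$, we have $d_D(g(v),g^{N+1}(\xi))\lesssim1$. Also $d_D(g^{N+1}(o_k),\alpha)\le d_X(o,\alpha)\lesssim\delta$, by Lemma \ref{lift} and Step 3. It remains to prove that
\begin{equation}\label{tail}
d_D(g^{N+1}(\xi),g^{N+1}(o_k))\lesssim\delta L^3.
\end{equation}
If $k=0$ the two points coincide, so assume $k\ge1$. We construct a short path in $X$ from $\xi$ to $o_k$, and then check that it lifts correctly.

Put $k_0=k$. While $k_i\ge1$, let $W_i$ be the component of $(\R/\Z)\setminus\{\mu_j:j<k_i\}$ which contains $\mu_{k_i}$. The ends of $W_i$ have indices $k_i-a'$ and $k_i-b'$, where $a',b'$ are the last returns of the two signs not exceeding $k_i$. Choose an end whose index $k_{i+1}$ is least. Since $a'+b'>k_i$, we have $k_{i+1}<k_i/2$. So $k_r=0$ for some $r\lesssim L$. Note that $\mu_k\in W_0\subset W_1\subset\dots\subset W_{r-1}$.

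Lift these arcs to nested intervals in $\R$. Let $T_i$ be the closed rectangle with angles between $\mu_k$ and the chosen end $\mu_{k_{i+1}}$ of $W_i$, and with times in $[k_{i+1},k_i]$. The union $T$ of these rectangles retracts horizontally onto the {\it spine} $\{\mu_k\}\times[0,k]$, so it is contractible.

Let $\Gamma$ be the following path in $T$. It starts at $(\mu_k,0)$ and runs horizontally to $(\mu_0,0)$. Then, for $i=r-1,\dots,0$, it runs vertically from $(\mu_{k_{i+1}},k_{i+1})$ to time $k_i$, and horizontally to $(\mu_{k_i},k_i)$. Thus $\psi(\Gamma)$ joins $\xi$ to $o_k$.

The part of $\psi(\Gamma)$ from $o_{k_{i+1}}$ to $o_{k_i}$ stays in $g^{k_{i+1}}(V)$ until it reaches a point $g^{k_{i+1}}(e_\sigma(k_i-k_{i+1}))$. By Step 3, this portion is homotopic in $X$ to a path of length $\lesssim\delta L^2$. The rest is a horizontal arc at time $k_i$, of angular length at most $2^{1-k_i}$ by (\ref{short}). The punctures of $X$ have half-integer times, so this arc has bounded $\rho_X$-length. So does the first horizontal arc. Therefore $\psi(\Gamma)$ is homotopic in $X$ to a path of length $\lesssim\delta L^3$. By Lemma \ref{lift}, (\ref{tail}) is a consequence of the following claim.\\

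{\bf Claim.} For $0\le j\le N+1$ there are continuous maps $\psi_j:T\to\C$, with $\psi_0=\psi$ and $f\circ\psi_j=\psi_{j-1}$, which agree with $g^j\circ\psi$ on the spine.\\

Suppose that $\psi_{j-1}$ has been constructed. As $T$ is contractible, it suffices to show that $\psi_{j-1}$ omits the critical value $c$. Assume that $\psi_{j-1}(z)=c$ with $z\in T_i$. Then $\psi(z)=c_j$. So $z$ has time $t+\half$, where $t=N-j$ satisfies $0\le t<k_i\le k$. Let $I$ be the horizontal segment from the spine to $z$. Its angles run from $\mu_k$ to $2^{j-1}\theta$ inside $W_i$, so they contain no gap $J_l$ with $l\le t$.

Collapse the gaps as in Section \ref{sturm}. Then $I$ becomes an arc from $-k\omega$ to $j\omega$. Consider the points $l\omega$ with $j-m<l\le j$. They include $-k\omega$, because $j-m=-k-t-1$. The two of them adjacent to $j\omega$ have $l=j-a$ and $l=j-b$, and both these indices are at least $-t>-k$. So for one of these two values of $l$ the point $l\omega$ is interior to our arc. We cannot have $l\le0$, since $I$ would then cross $J_{-l}$ with $-l\le t$. Hence $1\le l<j$, and $\psi(I)$ crosses the slit $R_l$.

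Now let $l<j$ be the least index such that $\psi(I)$ meets $R_l$. It crosses $R_l$ exactly once, transversally and away from $c_l$. The map $g^{l-1}$ is univalent off $R_1\cup\dots\cup R_{l-1}$ and sends $R_l$ onto $R_1$. So on $I$ we have $\psi_{l-1}=g^{l-1}\circ\psi$, and $\psi_{l-1}(I)$ crosses $R_1$ exactly once. The path $\psi_l(I)$ starts in $A$, and therefore ends in $H$. But $\psi_l(z)=c_{j-l}\in A$. This contradiction proves the Claim.\\

{\it Step 5: the bound on $\lambda$}\\

Recall that $D\subset-V$, so that $d(-z,-w)\le d_D(z,w)$. By Steps 2 and 4,
$$d(o,h(v))\le d(o,-\alpha)+d_D(\alpha,g(v))\lesssim\delta L^3 .$$
Lemma \ref{critical} then gives $d(o,e_\pm(N))\lesssim\delta L^3$. The map $g$ sends $D$ into itself and fixes $\alpha$. So Step 4 and Lemma \ref{critical} also give $d_D(\alpha,g^k(h(v)))\lesssim\delta L^3$ for all $k\ge1$. Hence
$$d(o,h_k(o))\le d(o,-\alpha)+d(-\alpha,h_k(h(v)))+d(h(v),o)\lesssim\delta L^3 .$$
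Proposition \ref{chain}, now applied to $d$, yields
$$\lambda\lesssim\delta L^5=(\sqrt\lambda+L)L^5,$$
and therefore $\lambda\lesssim L^{10}$.

It remains to see that $j=0$ in Proposition \ref{torus}. Since $|\im\tau|\le|\tau'-p_s/s|$, that proposition gives $|\tau'-p_s/s|\lesssim L^{10}/N^2$. But $1/N\le p_s/s\le1-1/N$. So for large $N$ we have $0<\re\tau'<1$, that is, $\tau'=\tau$. This completes the proof of Theorem \ref{rays}. \qed

\section{Proof of Theorems \ref{Yoccoz} and \ref{explosion} and Corollary \ref{limbs}}\label{param}

We use the following standard facts \cite{DH,H,M}. The limb $L_{p/q}$ is the part of $\M$ cut off from the main cardioid by the parameter rays of angles $\theta_\pm$ and their common landing point. A hyperbolic component of period $n>1$ lies in a limb of denominator at most $n$. The only component of period at most $q$ in $L_{p/q}$ is the {\it satellite component} attached at its root, and the multiplier maps this component conformally onto $\D$. If the $q$th iterate of $Q_c$ has a multiple fixed point, then $c$ is the root of a hyperbolic component whose period divides $q$.

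\begin{prop}\label{discs}
There is an absolute constant $C$ such that, for every $c\in L_{p/q}$ and every $n\ge q$,
$$|q\tau-p|^2\le C(\log n)^{10}\,|\im\tau|\qquad\text{or}\qquad|\tau-p/q|\le n^{-3}.$$
\end{prop}

{\bf Proof} Let $W$ be the bounded Jordan domain enclosed by the rays of angles $\theta_\pm$, the root, and the arc of the equipotential $G_c(0)=2^{-q-1/2}$ with angles in $[\theta_-,\theta_+]$. Then $L_{p/q}\subset\overline W$, and $\tau$ is holomorphic near $\overline W$.

Let $c\in\partial W$ be different from the root. Choose $N\ge q$ so that $G_c(0)$ is within a factor $2$ of $2^{-N-1/2}$. Choose an irrational $\omega$ so close to $p/q$, on the appropriate side, that $\theta(\omega)$ is within $2^{2-N}$ of the angle of $c$, and that $p/q$ is one of the two fractions in Theorem \ref{rays}. Call the other fraction $p'/q'$, so that $q+q'>N$.

The external angle and the potential identify the universal cover of $\C\setminus\M$ with a half-plane. In it, $c$ is at bounded hyperbolic distance from the parameter of Theorem \ref{rays}. Outside $\M$ both fixed points are repelling, so $\tau$ continues to a holomorphic map from this half-plane to the lower half-plane. There the logarithms of $|q\tau-p|^2/|\im\tau|$ and $|q'\tau-p'|^2/|\im\tau|$ are Busemann functions, and so are $1$-Lipschitz. By Theorem \ref{rays} and the Schwarz lemma, at $c$ we have
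$$|q\tau-p|^2+|q'\tau-p'|^2\lesssim(\log N)^{10}\,|\im\tau|.$$
If $N\ge2q$ then $q'>N/2$, and therefore
$$|\tau-p/q|\le|\tau-p'/q'|+\frac1{qq'}\lesssim\frac{(\log N)^{10}}{N^2}+\frac1N\lesssim\frac1N .$$
So there is an absolute $C_1$ such that the second alternative of the proposition holds if $N\ge C_1n^3$. If $N<C_1n^3$ the first alternative holds.

Thus $\tau(\partial W)$ lies in the union of two closed round discs: one in the lower half-plane tangent to $\R$ at $p/q$, and one centred at $p/q$. This union has connected complement. By the maximum principle it contains $\tau(\overline W)$. \qed\\

{\bf Proof of Theorem \ref{Yoccoz}.} The fixed point is $\alpha$, and $c\in L_{p/q}$. Apply Proposition \ref{discs} with $n=q$, and use $|\im\tau|\le|\tau-p/q|$. \qed\\

{\bf Proof of Theorem \ref{explosion}.} Let $\mathcal B$ be the open disc with centre $p/q$ and radius $r=\kappa q^{-2}(\log q)^{-10}$. For small $\kappa$ we have $r<q^{-2}/2$. Since $\cos(2\pi p/q)\le1-8/q^2$, we may also assume that $\re e^{2\pi i\tau}<1$ on $\mathcal B$. Then for $\tau\in\mathcal B$ the map $P_\tau$ is conjugate to a polynomial $Q_c$ with $c\ne1/4$ and $\tau(c)=\tau$.

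Suppose that such a $c$ lies in $L_{p'/q'}$, where $q'\le q$ and $p'/q'\ne p/q$. Then $|\tau-p'/q'|>1/(2qq')\ge q^{-3}$. So Proposition \ref{discs}, applied to $p'/q'$ with $n=q$, gives
$$\frac1{4q^2}\le|q'\tau-p'|^2\le C(\log q)^{10}r=\frac{C\kappa}{q^2}.$$
This is false for small $\kappa$. Hence $\mathcal B$ meets no limb of denominator at most $q$ other than $L_{p/q}$. By the facts recalled above, its centre is the only point of $\mathcal B$ at which the $q$th iterate has a multiple fixed point. \qed\\

{\bf Proof of Corollary \ref{limbs}.} Let $c_0$ be the root of $L_{p/q}$ and let $\zeta_0=e^{2\pi ip/q}$. Then
\begin{equation}\label{convert}
c-c_0=\tfrac14(\zeta-\zeta_0)(2-\zeta-\zeta_0),\qquad|1-\zeta_0|=2\sin(\pi p/q)\ge4/q.
\end{equation}
So the upper bound follows from Theorem \ref{Yoccoz}.

For the lower bound keep $\mathcal B$ and $r$ as above, and let $S$ be the satellite component in the coordinate $\tau$. By (\ref{convert}) and the connectedness of $S$, it suffices to find a point of $S$ whose distance from $p/q$ is at least a fixed multiple of $r$. We may therefore assume that $S$ lies within $r/4$ of $p/q$. Let $\tau_0$ be the centre of $S$, and write $|\tau_0-p/q|=\epsilon r$.

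For $\tau\ne p/q$ close to $p/q$, the $q$th iterate of $P_\tau$ has $q+1$ fixed points near $0$, namely $0$ and a cycle of period $q$. Let $\varrho(\tau)$ be the multiplier of this cycle, with $\varrho(p/q)=1$. The sum of the holomorphic indices of these fixed points is
$$\frac1{1-e^{2\pi iq\tau}}+\frac q{1-\varrho(\tau)}.$$
It stays bounded as $\tau\to p/q$, and hence $|\varrho'(p/q)|=2\pi q^2$.

By Theorem \ref{explosion} and its proof, $\varrho$ continues holomorphically to $\mathcal B$, and $|\varrho|\ge1$ outside $S$. Its only zero is a simple zero at $\tau_0$. So
$$u(\tau)=\log\left|\frac{2r\varrho(\tau)}{\tau-\tau_0}\right|$$
is harmonic on $\mathcal B$. It is positive near $\partial\mathcal B$, and therefore everywhere. Harnack's inequality gives $|\nabla u(p/q)|\le2u(p/q)/r=2\log(2/\epsilon)/r$. It follows that
$$\frac1\epsilon-2\log\frac2\epsilon\le r\,|\varrho'(p/q)|=2\pi q^2r\le\pi .$$
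Thus $\epsilon$ is bounded below by an absolute constant. \qed

\begin{thebibliography}{BLyu}

\bibitem[BLyu]{BLyu} A.~M. Benini, M. Lyubich, {\it Repelling periodic points and landing of rays for post-singularly bounded exponential maps}, Ann. Inst. Fourier 64 (2014).

\bibitem[Bi]{Bi} B. Bielefeld (ed.), {\it Conformal dynamics problem list}, arXiv:math/9201271.

\bibitem[BC]{BC} X. Buff, A. Ch\'eritat, {\it Upper bound for the size of quadratic Siegel disks}, Invent. Math. 156 (2004); preprint version arXiv:math/0305080.

\bibitem[BL]{BL} S. Bullett, L. Lomonaco, {\it Dynamics of modular matings}, arXiv:1707.04764.

\bibitem[BS]{BS} S. Bullett, P. Sentenac, {\it Ordered orbits of the shift, square roots, and the devil's staircase}, Math. Proc. Cambridge Philos. Soc. 115 (1994).

\bibitem[DH]{DH} A. Douady, J.~H. Hubbard, {\it \'Etude dynamique des polyn\^omes complexes I, II}, Publ. Math. Orsay (1984--85).

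\bibitem[DL]{DL} D. Dudko, M. Lyubich, {\it Uniform a priori bounds for neutral renormalization}, arXiv:2210.09280.

\bibitem[DLS]{DLS} D. Dudko, M. Lyubich, N. Selinger, {\it Pacman renormalization and self-similarity of the Mandelbrot set near Siegel parameters}, J. Amer. Math. Soc. 33 (2020).

\bibitem[H]{H} J.~H. Hubbard, {\it Local connectivity of Julia sets and bifurcation loci: three theorems of J.-C. Yoccoz}, in Topological Methods in Modern Mathematics, Publish or Perish (1993).

\bibitem[HS]{HS} J.~H. Hubbard, D. Schleicher, {\it The spider algorithm}, in Complex Dynamical Systems, Proc. Sympos. Appl. Math. 49 (1994).

\bibitem[Kahn]{Kahn} J. Kahn, {\it A priori bounds for some infinitely renormalizable quadratics: I. Bounded primitive combinatorics}, arXiv:math/0609045.

\bibitem[Kap]{Kap} A. Kapiamba, {\it An optimal Yoccoz inequality for near-parabolic quadratic polynomials}, arXiv:2103.03211.

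\bibitem[Le]{Le} G. Levin, {\it On Pommerenke's inequality for the eigenvalues of fixed points}, Colloq. Math. 62 (1991).

\bibitem[M]{M} J. Milnor, {\it Periodic orbits, external rays and the Mandelbrot set: an expository account}, Ast\'erisque 261 (2000).

\bibitem[P]{P} Ch. Pommerenke, {\it On conformal mapping and iteration of rational functions}, Complex Variables Theory Appl. 5 (1986).

\end{thebibliography}

\end{document}
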